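# Vorst's conjecture for noetherian rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $K_{d+1}$-regular noetherian ring of Krull dimension $d$ is regular. This settles Vorst's conjecture over arbitrary fields. It also answers a question of Kerz, Strunk and Tamme, including in mixed characteristic and without their excellence hypothesis. For excellent $\mathbb Q$-algebras of dimension $d\ge2$ we show that $K_d$-regularity already suffices.

## 1. Introduction

A commutative ring $A$ is *$K_n$-regular* if $K_n(A)\to K_n(A[T_1,\dots,T_m])$ is bijective for all $m$. Regular noetherian rings are $K_n$-regular for all $n$. In 1979 Vorst [Vo] conjectured that a $K_{d+1}$-regular ring of dimension $d$, essentially of finite type over a field, is regular. The previously known results are these.

- Vorst proved the case $d\le1$.
- Cortiñas, Haesemeyer and Weibel [CHW] proved the conjecture in characteristic zero.
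- Geisser and Hesselholt [GH] treated infinite perfect fields, assuming resolution of singularities.
- Kerz, Strunk and Tamme [KST] treated excellent $\mathbb Q$-algebras. They also treated excellent $\mathbb F_p$-algebras with $F$-finite residue fields, but with $d$ replaced by the $p$-dimension. For an algebra of finite type over $k$ this is $d+\log_p[k:k^p]$, so the conjecture follows when $k$ is perfect.
- In mixed characteristic, [KST, Theorem C] concerns excellent rings of dimension one with perfect residue fields of odd characteristic.
- Better bounds are known for special singularities: complete intersections in characteristic zero [HW, Sh], toric varieties [HH], and complex finite quotients [SS].

Question D of [KST] asks whether Vorst's statement holds for all excellent rings. We prove it for all noetherian rings.

**Theorem A.** *Let $A$ be a $K_n$-regular noetherian ring. Then $A_{\mathfrak p}$ is regular for every prime $\mathfrak p$ of height less than $n$. In particular:*

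1. *a noetherian ring of dimension $d$ is regular if and only if it is $K_{d+1}$-regular;*
2. *a noetherian ring is regular if and only if it is $K_n$-regular for all $n$.*

Vorst's bound is sharp in dimensions $0$ and $1$. In characteristic zero it is sharp in no other dimension.

**Theorem B.** *An excellent $K_d$-regular $\mathbb Q$-algebra of dimension $d\ge2$ is regular.*

For $d=2$ this answers a question of Haesemeyer and Weibel [HW, §3]. We do not know whether $K_2$-regularity suffices in all dimensions.

**Method.** The proofs in [GH, KST] use the vanishing of homotopy $K$-theory above the $p$-dimension, which is unavailable in the degree we need. We argue differently. In §2 we show that $K$-regularity forces Hochschild homology, over any base, to satisfy cdh descent in a range. This extends a characteristic zero result of [CHW, CHWW]. In §4 we prove a residue formula of Briançon–Skoda type for cdh-sheafified Hochschild homology.

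Let $r$ be the embedding dimension of a minimal counterexample. We show that $d\ge2$ and $r\ge d+2$ (§3), and then that $2d\le r\le 2d+1$ (§5). Finally we exclude these two values (§6).

The cofibre sequence in §2 is modelled on the equivalence $\mathrm{TR}/V\simeq\mathrm{THH}$ of [AN]. Koszul complexes on blow-ups are used in a similar way, for the structure sheaf, in [MMRS] and [Pa]. The idea of detecting classes in a square-zero quotient comes from [GH].

*Remark.* We do not use [KST, Theorem C]. Its proof in the arXiv version needs $\{1+p,1+\epsilon\}\ne0$ in $K_2(W_2(k)[\epsilon]/p\epsilon)$. This appears to conflict with the isomorphism $K_2(R[\epsilon],\epsilon)\cong\Omega^1_R$ of [vdK1] for $R=\mathbb Z/p^2$. Proposition 3.4 gives an independent proof.

**Conventions.** $K$-theory is nonconnective. Hochschild homology and tensor products of complexes are derived. A spectrum is $n$-connective if $\pi_i=0$ for $i<n$. We write $M/\!/x$ for the tensor product of $M$ with the Koszul complex of a sequence $x$. For a closed subscheme $E\subset Y$ and a presheaf $G$, we write $G(Y,E)$ for the fibre of $G(Y)\to G(E)$, and similarly for ideals. The space of lines in $L$ is $\mathbb P(L)$.

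## 2. From $K$-regularity to Hochschild homology

$K_n$-regularity implies $K_{n-1}$-regularity and passes to localizations ([Vo, 1.9, 2.1], [We2, V.8]). For $n\ge1$ it implies reducedness and passes to strict henselizations [vdK2, Theorem 3.2]. By induction on the height, Theorem A reduces to proving that $A$ is regular in the following situation, with $n=d+1$.

**Setting.** $A_0$ is a strictly henselian noetherian local ring of dimension $d$. It is $K_n$-regular with $n\geq1$, and its punctured spectrum is regular. Its completion is $(A,\mathfrak m,k)$. Put $p=\operatorname{char}k\ge0$, $V=\mathfrak m/\mathfrak m^2$ and $r=\dim V$.

Thus $A$ is excellent and $k$ is separably closed. We do not assume that the punctured spectrum of $A$ is regular.

For a presheaf of spectra $G$ on $A$-schemes of finite type, let $G^c$ be its cdh sheafification. It depends only on the values of $G$ on affines. Since cdh descent is a Mayer–Vietoris condition, $G\mapsto G^c$ commutes with colimits of presheaves. Equivalences of cdh sheaves can be tested on henselian valuation rings [Voe, GK].

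Let $\Lambda\to A$ be any ring map, and put
$$H=\mathrm{HH}(-/\Lambda),\qquad F=\operatorname{fib}\big(H(A)\to H^c(A)\big).$$

**Lemma 2.1.** *The sheaf $H^c$ is quasi-coherent, that is, $H^c(R)[1/f]\simeq H^c(R[1/f])$. The same holds for $\mathrm{THH}^c$.*

*Proof.* On $R$-schemes, both $Z\mapsto H^c(Z)[1/f]$ and $Z\mapsto H^c(Z[1/f])$ are cdh sheaves. If $O$ is a henselian valuation ring, then $O[1/f]$ is zero or a henselian valuation ring. So both stalks at $O$ equal $H(O[1/f])$. ∎

**Proposition 2.2.** *$R\Gamma_{\mathfrak m}F$ is $n$-connective.*

*Proof.* Choose generators $z_1,\dots,z_r$ of $\mathfrak m$. Let $\Psi(G)$ be the total fibre of the cube obtained by evaluating $\operatorname{fib}(G\to G^c)$ on the rings $A[1/\prod_{j\in J}z_j]$, for $J\subset\{1,\dots,r\}$. The functor $\Psi$ preserves colimits, so
$$R\Gamma_{\mathfrak m}F=\Psi(H)=\Psi(\mathrm{THH})\otimes_{\mathrm{THH}(\Lambda)}\Lambda .$$
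It suffices to show that $\Psi(\mathrm{THH})$ is $n$-connective.

Write $NG(R)=\operatorname{fib}(G(R[T])\to G(R))$. The fibre of $NK\to N\mathrm{TC}$ is a cdh sheaf [LT]. Also $NK^c=0$, because $NK$ vanishes on valuation rings [KST, Lemma 4.3]. Using excision [TT, 3.19] and the regularity of the punctured spectrum of $A_0$, we get
$$\Psi(N\mathrm{TC})\simeq NK(A\text{ on }\mathfrak m)\simeq NK(A_0).$$
This spectrum is $(n+1)$-connective.

Let $\mathcal L$ be the space of free loops of positive degree in a circle. By [NS, §IV.3], $N\mathrm{TC}(R)=\mathrm{TC}(\mathrm{THH}(R)\otimes\mathcal T)$, where
$$\mathcal T=\mathbb S[\mathcal L]=\bigoplus_{m\ge1}\mathbb S[S^1/C_m].$$
The cyclotomic structure on $\mathcal T$ is given by precomposition of loops.

If $p=0$, this gives $N\mathrm{TC}=(\mathrm{THH}\otimes\mathcal T)^{hS^1}=\bigoplus_{m\ge1}\Sigma\mathrm{THH}$, and we are done.

Let $p>0$. The group $C_p$ acts on $\mathcal T$ by rotating the *target* circle, and this action respects the cyclotomic structure. The $p$-fold covering of the target identifies $\mathcal L_{hC_p}$ with the space of loops of positive degree divisible by $p$. We obtain a cofibre sequence of cyclotomic spectra
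$$\mathcal T_{hC_p}\to\mathcal T\to\mathcal T'=\bigoplus_{p\nmid m}\mathbb S[S^1/C_m].$$

The $C_p$-Tate construction of $\mathrm{THH}(R)\otimes\mathcal T'$ vanishes. So its $\mathrm{TC}$ agrees $p$-adically with its homotopy $S^1$-fixed points. The term $m=1$ contributes a natural summand $\Sigma\mathrm{THH}(R)$.

The functor $\mathrm{TC}/p$ preserves colimits of connective cyclotomic spectra [CMM, §2]. Hence $\Sigma\Psi(\mathrm{THH})\otimes\mathbb S/p^\infty$ is a retract of the cofibre of a map
$$N_{hC_p}\to N,\qquad N=NK(A_0)\otimes\mathbb S/p^\infty .$$

The group $NK_{n+1}(A_0)$ is torsion. Indeed, it is a continuous module over the big Witt ring of $\mathbb Z$, and inverting the Teichmüller element $[p]$ turns it into $NK_{n+1}(A_0[1/p])=0$ ([Vo, §1], [We1], [vdK2]). Each truncated Witt ring of $\mathbb Z$ is finite modulo any power of $[p]$.

Therefore $N$ is $(n+2)$-connective. The homotopy groups of $\Psi(\mathrm{THH})$ are $p$-power torsion, so the retract above is $\Sigma^2\Psi(\mathrm{THH})$. The claim follows. ∎

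**Corollary 2.3.** *Let $P$ be a connective $H(A)$-module whose homotopy groups are $\mathfrak m$-power torsion. Then $\pi_iP\to\pi_i(H^c(A)\otimes_{H(A)}P)$ is bijective for $i<n$. Moreover, $A$ is reduced.*

*Proof.* The fibre of $P\to H^c(A)\otimes_{H(A)}P$ is $R\Gamma_{\mathfrak m}F\otimes_{H(A)}P$, which is $n$-connective. Nilpotent elements vanish in $\pi_0H^c(A)$. Taking $P=H(A)\otimes_AA/\mathfrak m^j$ shows that they lie in every $\mathfrak m^j$. ∎

This settles $d=0$. **In §§3, 5 and 6 we assume $n=d+1$.**

## 3. Complete intersections, curves, and embedding codimension one

Let $d\ge1$. Write $A=S/I$, where $(S,\mathfrak n)$ is complete regular local of dimension $r$ and $I\subset\mathfrak n^2$. In this section $\Lambda=S$.

The modules $\pi_iH(A)$ are finitely generated, with $\pi_0=A$ and $\pi_2=I/I^2$. Write $\sigma f\in\pi_2H(A)$ for the class of $f\in I$. If $A$ is a complete intersection, then $\pi_*H(A)$ is the divided power algebra on the free module $I/I^2$.

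Let $U$ be the punctured spectrum of $A$. Let $Y$ be the blow-up of $\mathfrak m$, with exceptional divisor $E$. Choose a reduction $(x_1,\dots,x_d)$ of $\mathfrak m$. The charts $Y_i=\operatorname{Spec}A[\mathfrak m/x_i]$ cover $Y$.

**Lemma 3.1.** *For $i\le d+1$, the image of $\pi_iH(Y,E)\to\pi_iH(U)$ lies in the image of $\pi_iH(A)$.*

*Proof.* Since $H^c(Y,E)=H^c(A,\mathfrak m)$, such a class has zero boundary in $\pi_{i-1}R\Gamma_{\mathfrak m}H^c(A)$. By Proposition 2.2 it has zero boundary in $\pi_{i-1}R\Gamma_{\mathfrak m}H(A)$. ∎

**Lemma 3.2.** *For $f\in I$, the class $\sigma f/x_1\in\pi_2H(A[1/x_1])$ extends to a class $h_f\in\pi_2H(Y_1)$.*

*Proof.* Write $f=\sum a_{ij}z_iz_j$, where the $z_i$ generate $\mathfrak n$. Lift $x_1$ to $x\in S$. Present $O=A[\mathfrak m/x_1]$ as $S[u_1,\dots,u_r]/J$, with $u_i\mapsto z_i/x$. Then $J$ contains $e_i=xu_i-z_i$ and $f'=\sum a_{ij}u_iu_j$. Put
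$$h=xf'-\sum a_{ij}(u_ie_j+u_je_i)\in J.$$
We have $dh=0$ in $\Omega^1_{S[u]/S}\otimes O$, and $xh\equiv f$ modulo $J^2$. So $h$ defines a class in $\pi_1L_{O/S}$ extending $\sigma f/x_1$. The map $\pi_2H(O)\to\pi_1L_{O/S}$ is surjective, and it is bijective after inverting $x$. ∎

**Proposition 3.3.** *If $A$ is a complete intersection, then $A$ is regular.*

*Proof.* Suppose $I\neq0$. Let $f$ be a minimal generator of $I$, and let $z\in\mathfrak m$. Consider
$$\zeta=\frac{z\,\gamma_d(\sigma f)}{x_1\cdots x_d}\in\pi_{2d}H(A[1/x_1\cdots x_d]).$$
It is the restriction of a unit multiple of $z\,\gamma_d(h_f)$ on $Y_1\cap\dots\cap Y_d$. Because $z\in\mathfrak m$, that class lifts to homology relative to $E$. Thus the Čech class of $\zeta$ in $\pi_{d+1}H(U)$ comes from $\pi_{d+1}H(Y,E)$.

By Lemma 3.1, $\zeta$ vanishes in $\pi_dR\Gamma_{\mathfrak m}H(A)=H^d_{\mathfrak m}(\Gamma^d(I/I^2))$. As $A$ is Cohen–Macaulay, this means $z\in(x_1,\dots,x_d)$. So $\mathfrak m$ has $d$ generators. ∎

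**Proposition 3.4.** *If $d=1$, then $A$ is regular.*

*Proof.* Put $x=x_1$ and $O=A[\mathfrak m/x]$. Lemma 3.1 for $i=0$ gives $xO\subset A$. Hence $\mathfrak m=xO$ and $\mathfrak m^2=x\mathfrak m$. So $A/x$ has length $r$, and its maximal ideal has square zero. Since $x$ is a nonzerodivisor, $I$ is minimally generated by $\binom r2$ elements.

Let $M$ be the image of $I/I^2$ in $(I/I^2)[1/x]$. It is torsion-free of rank $r-1$. By Lemma 3.2 and Lemma 3.1 for $i=2$, it contains $xO\cdot\sigma f/x$ for all $f\in I$. Thus $M$ is an $O$-module, and $\mathfrak mM=xM$. It follows that
$$\binom r2\ge\operatorname{length}(M/xM)=(r-1)r .$$
So $r=1$. ∎

**Proposition 3.5.** *If $d\ge2$, then $r\ne d+1$.*

*Proof.* Suppose $r=d+1$. Since $A$ is reduced, $I=(f)\cap I'=fI'$, where $f$ is squarefree and $I'$ is the intersection of the minimal primes of $I$ of height at least two. By Proposition 3.3 there is such a prime $\mathfrak p$.

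The derived completion of $F$ is the limit of the complexes $F/\!/(z_1^j,\dots,z_r^j)$. These are $3$-connective, and the transition maps are surjective on $\pi_3$. So the completion is $3$-connective. As $H(A)$ is complete, the map $I/I^2\to\pi_2H^c(A)$ has an $A$-linear retraction $\tau$. At the minimal primes of $A$ both maps are bijective.

Let $g\in I'$. By descent for the closed cover $V(f)\cup V(I')$, the pair $(g\,\sigma f,0)$ lifts to some $e\in\pi_2H^c(A)$. Write $\tau(e)=\sigma(fg')$ with $g'\in I'$. Comparing at the minimal primes gives $g-g'\in(f)$ and $g'\in\mathfrak p^2S_{\mathfrak p}$. Hence
$$I'=(I'\cap\mathfrak p^2S_{\mathfrak p})+fI'.$$
Nakayama's lemma gives $I'\subset\mathfrak p^2S_{\mathfrak p}$. This contradicts $I'S_{\mathfrak p}=\mathfrak pS_{\mathfrak p}$. ∎

## 4. A residue formula

From now on $d\ge2$. Let $\Lambda\to A$ be a coefficient field if $A$ contains a field, and a map from a Cohen ring of $k$ otherwise. In both cases $\Lambda/p=k$. All differential forms are relative to $\Lambda$, and they act through the usual map $\Omega^*_R\to\pi_*H(R)$. This section does not use Proposition 2.2, apart from the fact that $A$ is reduced.

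### Branches

Fix a subspace $W\subset V$ of dimension $m\ge d$. Lift a basis to $y_1,\dots,y_m\in\mathfrak m$, and put $\mathfrak a=(y_1,\dots,y_m)$. We lift elements of $W$ to $\Lambda$-linear combinations of the $y_i$, and denote the lifts by the same letters.

Let $Y$ now be the blow-up of $\mathfrak a$, with exceptional divisor $E$ and $\mathcal O(1)=\mathfrak a\mathcal O_Y$. Its closed fibre $Z\subset\mathbb P(W^*)$ has dimension at most $d-1$. Let $Y'\to Y$ be the normalization, and let $E'$ be the reduced preimage of $E$.

At the generic point of a $(d-1)$-dimensional component of $Z$, the local ring of $Y$ has dimension one. By excellence, these points have an open neighbourhood $Y^\circ$ over which:

- $Y'\to Y$ is an isomorphism away from $E$;
- $Y'$ and $E'$ are regular, and each component of $E'$ dominates a $(d-1)$-dimensional component of $Z$;
- along $E'$, each of $\mathfrak a$, $\mathfrak m$ and $(p)$ locally generates zero or a power of the ideal of $E'$.

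Let $x_1,\dots,x_d\in W$ be *general*. This means that they lie in a dense open subset of $W^d$, which we may shrink finitely many times. Put $x=(x_2,\dots,x_d)$, and let $L\subset W^*$ be the zero space of $x$. Then $Z\cap\mathbb P(L)$ is finite and avoids $x_1=0$. It also avoids any prescribed closed set of dimension at most $d-2$. In particular it lies in $Y^\circ$.

A *branch* is the local ring $R$ of $Y'$ at a point over $Z\cap\mathbb P(L)$. Let $\varpi\in R$ be an equation of $E'$. Then $x_1=u\varpi^e$ for a unit $u$. Let $\Omega^*_R(\log)$ be the exterior algebra on
$$(\Omega^1_R\oplus R\,\mathrm{dlog}\,\varpi)/(d\varpi-\varpi\,\mathrm{dlog}\,\varpi).$$
Put $\mathrm{dlog}\,x_1=du/u+e\,\mathrm{dlog}\,\varpi$. For $z\in x_1R$ put
$$\delta z=d(z/x_1)+(z/x_1)\,\mathrm{dlog}\,x_1,\qquad\text{so that}\quad dz=x_1\,\delta z.$$

**Proposition 4.1.** *For each branch there is an $\Omega_A^*$-linear map $\rho_R\colon\Omega^*_R(\log)\to\pi_*(H^c(A)/\!/x)$ that vanishes on multiples of $x_2/x_1,\dots,x_d/x_1$. For $w_1,\dots,w_d\in W$ and $0\le i\le d$, these maps satisfy*
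$$w_1\cdots w_i\,dw_{i+1}\cdots dw_d=\sum_R\rho_R\Big(\frac{x_1}{\varpi}\cdot\frac{w_1}{x_1}\cdots\frac{w_i}{x_1}\,\delta w_{i+1}\cdots\delta w_d\Big).\tag{4.1}$$

*Proof.* Let $\mathcal M$ be the quasi-coherent complex on $Y$ whose sections over an open set $U$ are $H^c(U,U\cap E)$. By descent, $R\Gamma(Y,\mathcal M)=H^c(A,\mathfrak a)$, and this maps to $H^c(A)$.

*Step 1: forms are divisible.* Let $Y_0$ be the blow-up of the origin in $\mathbb A^m_\Lambda$, with exceptional divisor $E_0$. Let $\mathcal M_0$ be the sheaf $H(-,E_0)$ on $Y_0$. It maps to $\mathcal M$ along $Y\to Y_0$. We have $\Omega^1_{Y_0}(\log E_0)=\mathcal O(-1)^m$. So the Hochschild–Kostant–Rosenberg theorem gives
$$\pi_j\mathcal M_0(l)=\textstyle\bigwedge^j(\Lambda^m)\otimes\mathcal O(l+1-j).$$
For $l\ge0$ these sheaves have no higher cohomology. Give $y_i$ and $dy_i$ weight one. Then every homogeneous polynomial form $\beta$ of weight $l+1$ lifts to a class $\tilde\beta\in\pi_*R\Gamma(Y_0,\mathcal M_0(l))$.

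*Step 2: restriction to a curve.* Put
$$\mathcal K=\bigotimes_{i=2}^d\operatorname{cofib}\big(x_i\colon\mathcal O\to\mathcal O(1)\big).$$
The inclusion $\mathcal O(1)\subset\mathcal O$ induces a map $\mathcal K\to\mathcal O/\!/x$. The composite $\mathcal O(d-1)\to\mathcal O\to\mathcal O/\!/x$ factors through it. We get $H(A)$-linear maps
$$R\Gamma(Y,\mathcal M(d-1))\to R\Gamma(Y,\mathcal M\otimes\mathcal K)\to H^c(A)/\!/x .\tag{4.2}$$

The support of $\mathcal K$ is proper over $A$ with finite closed fibre. It is therefore finite over $A$ and contained in $Y^\circ$. Over $Y^\circ$, descent identifies $\mathcal M$ with the direct image of $H^c(-,E')$. The preimage of the support in $Y'$ is a disjoint union of local schemes, since $A$ is henselian. After trivializing $\mathcal O(1)$ by $x_1$, the middle term of (4.2) becomes
$$\bigoplus_RH^c(R,\varpi)/\!/(x_2/x_1,\dots,x_d/x_1).$$

*Step 3: logarithmic forms.* The polynomial ring $\Lambda[\varpi]$ provides classes $[\varpi]\in\pi_0H(R,\varpi)$ and $[d\varpi]\in\pi_1H(R,\varpi)$. They satisfy $d\varpi\,[\varpi]=\varpi[d\varpi]$ and $d\varpi\,[d\varpi]=0$. So there is an $\Omega^*_R$-linear map
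$$\ell\colon\Omega^*_R(\log)\to\pi_*H(R,\varpi),\qquad \ell(1)=[\varpi],\quad\ell(\mathrm{dlog}\,\varpi)=[d\varpi].$$
Define $\rho_R$ as $\ell$ followed by the second map of (4.2).

A computation in $\Lambda[\varpi,u^{\pm1}]$ gives $[x_1]=\ell(x_1/\varpi)$ and $[dx_1]=\ell((x_1/\varpi)\,\mathrm{dlog}\,x_1)$. Let $\beta$ be the left side of (4.1). On the $x_1$-chart of $Y_0$, write $\beta/x_1^d=\gamma+\gamma'\,\mathrm{dlog}\,x_1$ with $\gamma,\gamma'$ regular. There $\tilde\beta$ equals $\gamma[x_1]+\gamma'[dx_1]$. At $R$ it therefore equals $\ell\big((x_1/\varpi)(\gamma+\gamma'\,\mathrm{dlog}\,x_1)\big)$. This proves (4.1). ∎

### Leading terms

Call a branch *principal* if $x_1R=\mathfrak mR$. If $W=V$, every branch is principal. At a branch that is not principal, $x_1/\varpi\in\mathfrak mR$.

At a principal branch put $\bar R=R/\varpi$. Define $\xi\in V^*\otimes\bar R$ by $\xi(z)=z/x_1$. Then $\delta$ induces a linear map $V\otimes\bar R\to\Omega^1_R(\log)/\varpi$, given by $\delta z=d\xi(z)+\xi(z)\,\mathrm{dlog}\,x_1$. Put
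$$R_L=\bar R/(\xi(x_2),\dots,\xi(x_d)),\qquad\Omega^*_{R,L}=\Omega^*_R(\log)\otimes_RR_L .$$
Over $R_L$, the restriction $\xi|_W$ lies in $L\otimes R_L$.

View $q\in\operatorname{Sym}^2V$ as a quadratic form on $V^*$. Let $\partial q\colon V^*\to V$ be its polar map, and let $V_q$ be the image of $\partial q$. The *rank* of $q$ is $\dim V_q$, and *nondegenerate* refers to $\partial q$. In characteristic two, $\partial q$ is alternating. Put
$$\mathcal Q=\ker(\operatorname{Sym}^2V\to\mathfrak m^2/\mathfrak m^3).$$

At a principal branch, for $z\in V$ and $q\in\mathcal Q$, we have modulo $\varpi$:
$$\xi(z)=0\ \Rightarrow\ \delta z=0,\qquad q(\xi)=0,\qquad\delta(\partial q(\xi))=0.\tag{4.3}$$
The last identity holds because $\delta(\partial q(\xi))=d(q(\xi))+2q(\xi)\,\mathrm{dlog}\,x_1$.

**Lemma 4.2.** *Let $m>d$, and let $q\in\operatorname{Sym}^2V$ have $V_q\subset W$. For general $x_1,\dots,x_d$, every principal branch satisfies one of the following:*

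- *(α) $\xi$ vanishes on $V_q$, and hence so does $\delta$;*
- *(β) $\partial q(\xi)|_L$ is a unimodular element of $L^*\otimes\bar R$.*

*Proof.* Condition (α) holds over the components of $Z$ contained in the linear space $K$ defined by $V_q$. On the other components, $\mathbb P(L)$ avoids $K$. For $v\notin K$, the condition $v\in\mathbb P(L)$ has codimension $d-1$ in the space of all $L$. Since $\dim L\ge2$, also requiring $\partial q(v)|_L=0$ raises the codimension. As $\dim Z\le d-1$, this does not happen for general $L$. ∎

## 5. Bounding the embedding dimension

**Assume that $A$ is not regular.** By §3, $d\ge2$ and $r\ge d+2$. Let $t\in V$ be the class of $p$, which may be zero, and put $\bar V=V/kt$. A bar denotes reduction modulo $t$.

Call $B=A/J$ a *test ring* if $(p)+\mathfrak m^2\subset J\subset\mathfrak m$. Then $B=k\oplus V_B$, where $V_B$ is a quotient of $\bar V$ with square zero. We use two standard facts.

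- **(T1)** The map $\bigwedge^jV_B\to\mathrm{HH}_j(B/k,k)=V_B^{\otimes j}$ is antisymmetrization, so it is injective.
- **(T2)** If $\beta=\sum z_0\,dz_1\cdots dz_j$ vanishes in $\mathrm{HH}_j(B/k)$, where $z_i\in V$, then $d\beta=\sum z_0\wedge\dots\wedge z_j$ vanishes in $\bigwedge^{j+1}V_B$. This follows from (T1) by applying Connes' operator.

Let $P$ be one of the $H(A)$-algebras $\mathrm{HH}(B/k)$, $\mathrm{HH}(B/k,k)$ or $H(A)\otimes_AB$. Suppose that $x$ vanishes in $\pi_0P$. Then $H^c(A)\to H^c(A)\otimes_{H(A)}P$ extends to $H^c(A)/\!/x$. By Corollary 2.3, *in degrees at most $d$ we may regard the $\rho_R$ as maps to $\pi_*P$, and (4.1) holds there.*

**Lemma 5.1.** *Let $x_1,\dots,x_d\in W$ be general, and let $\alpha\in\bigwedge^dW$.*

1. *If $\delta\alpha=0$ in $\Omega^d_{R,L}$ at every principal branch, then $\bar\alpha=0$ in $\bigwedge^d\bar V$.*
2. *If $x_1,\dots,x_d$ vanish in a test ring $B$, then $z\alpha=0$ in $\pi_d(H(A)\otimes_AB)$ for all $z\in\mathfrak m$.*

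*Proof.* (1) At every branch, $(x_1/\varpi)\delta\alpha$ lies in $(\mathfrak m,x_2/x_1,\dots,x_d/x_1)\,\Omega^d_R(\log)$. Apply (4.1) in $\mathrm{HH}(B/k,k)$ for $B=k\oplus\bar V$, and use (T1).

(2) At every branch $zx_1/\varpi\in x_1R$. By (4.1), $z\alpha$ is a multiple of $x_1$. ∎

Apply (2) with $W=V$ and $V_B=\bar V/\langle x_1,\dots,x_d\rangle$. By (T2), $\bigwedge^{d+1}V_B=0$. Hence
$$\dim\bar V\le2d.\tag{5.1}$$

Next we produce quadratic relations. Let $\mathcal Q'\subset\operatorname{Sym}^2\bar V$ be the space of quadratic relations of $A/p$. Thus
$$A'=A/(p,\mathfrak m^3)=\operatorname{Sym}\bar V/(\mathcal Q',\bar V^3).$$
If $t\ne0$, then $\mathcal Q'$ is the image of $\mathcal Q$. If $t=0$, then $\mathcal Q$ has codimension at most one in $\mathcal Q'$. For $v\in\bar V^*$, let $v^\perp\subset\bar V^*$ be the common kernel of the linear forms $\partial q(v)$, $q\in\mathcal Q'$. Put $\mathcal P=\{\partial\bar q:q\in\mathcal Q\}$.

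**Lemma 5.2.** *Let $x_1,\dots,x_d\in W$ be general, and let $0\ne v\in\bar V^*$ vanish on them. Then $v^\perp\to W^*$ has rank less than $d$. Consequently $\dim\mathcal P\ge r-d$.*

*Proof.* The map $z\mapsto v(z)\epsilon$ defines a test ring $B=k[\epsilon]$. For $w\in v^\perp$, differentiation along $w$ defines a derivation $A'\to B$. Given $w_1,\dots,w_d\in v^\perp$, the cup product of these derivations gives a $B$-linear map $\pi_d(H(A)\otimes_AB)\to B$. It sends $z\alpha$ to $\epsilon\,v(z)\,\alpha(w_1,\dots,w_d)$. The first claim now follows from Lemma 5.1(2).

Take $W=V$. A suitable $v$ exists because $\dim\bar V>d$, and it satisfies $\dim v^\perp\le d-1$. So the polar forms of $\mathcal Q'$ span a space of dimension at least $\dim\bar V-d+1$. Whether or not $t=0$, this gives $\dim\mathcal P\ge r-d$. ∎

**Lemma 5.3.** *If $q\in\mathcal Q$ has rank $s$ with $1\le s\le2d-1$, then $s\le2$ and $0\ne t\in V_q$. In particular, $\bar q$ has rank at most one.*

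*Proof.* Suppose not. Choose $W\supset V_q$ of dimension $m=\max(s,d+1)$. Then $\dim L=m-d+1$ lies between $2$ and $d$. The space $N=\partial q(L)$ is a nonzero general subspace of $V_q$, and it is a proper subspace if $s\ge3$. In all cases under consideration, $N$ therefore injects into $\bar V$. Enlarge $N$ to a $d$-dimensional subspace of $W$ that injects into $\bar V$. Let $\alpha$ generate the top exterior power of that subspace, so that $\bar\alpha\neq0$.

At a branch of type (α), $\delta$ kills $N$. At a branch of type (β), $\partial q(\xi)$ is a unimodular element of $N\otimes R_L$, and $\delta$ kills it by (4.3). In both cases $\delta\alpha=0$ in $\Omega^d_{R,L}$. This contradicts Lemma 5.1(1). ∎

Since $\dim\mathcal P\ge2$, some $q\in\mathcal Q$ has $\bar q$ of rank at least two. By Lemma 5.3, $r\ge2d$. Together with (5.1), this leaves two cases:
$$r=2d,\qquad\text{or}\qquad r=2d+1\ \text{ and }\ t\ne0 .$$

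## 6. The two remaining cases

**Lemma 6.1.** *Suppose that all nonzero members of a two-dimensional space of polar forms on $k^{2d}$ are nondegenerate. Then $p>0$ and $p\mid d$.*

*Proof.* Over the separably closed field $k$, a nonconstant binary form without a rational zero has degree divisible by $p>0$. Apply this to the determinant if $p\ne2$, and to the Pfaffian if $p=2$. ∎

### 6.1. The case $r=2d+1$

Write $V=V_0\oplus kt$, and write each $q\in\mathcal Q$ as $q_0+tl$ with $q_0\in\operatorname{Sym}^2V_0$. We choose $q$, $W$ and a form $\beta$ as follows.

**(i)** Suppose that some $\partial q_0$ is nonzero and degenerate. Let $W\subset V_0$ be a hyperplane containing $V_{q_0}$. Complete $x$ to a basis of $W$ by $z_1,\dots,z_d$, and choose $z_0\in V_0\setminus W$. Put $\beta=z_0\,dz_1\cdots dz_d$.

**(ii)** Otherwise $p\mid d$ by Lemma 6.1. Choose $q$ with $q_0$ nondegenerate, and let $W=V_0$. Complete $x$ to a basis of $W$ by $z_0,\dots,z_d$. Put $\beta=\sum_i(-1)^iz_i\,dz_0\cdots\widehat{dz_i}\cdots dz_d$.

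Let $B=A/(p,x,\mathfrak m^2)$. In both cases $d\beta\ne0$ in $\bigwedge^{d+1}V_B$; in (ii) this uses $p\nmid d+1$. We show that every branch contributes zero to $\beta$ in $\mathrm{HH}_d(B/k)$, which contradicts (T2).

Write $\beta=\sum z_i\alpha_i$ with $\alpha_i\in\bigwedge^dW$. The contribution of $R$ is $\rho_R\big(\sum z_i(x_1/\varpi)\,\delta\alpha_i\big)$. With values in $\mathrm{HH}_d(B/k)$, the map $\rho_R$ kills all multiples of $p$ and of $\mathfrak m^2$. For $j\ge2$, it also kills all multiples of $x_j/x_1$ and of $dx_j=x_1\delta x_j$.

If $R$ is not principal, then $z_ix_1/\varpi\in\mathfrak m^2R$. If $pR=\mathfrak mR$, then $z_i\in pR$. Such branches contribute zero.

In the remaining case, $R$ is principal and $\xi(t)=0$. By (4.3), $q_0(\xi)=0$ and $\delta(\partial q_0(\xi))=0$. Put
$$\theta=\sum\xi(z_i)\,\alpha_i|_L\in\textstyle\bigwedge^dL^*\otimes R_L .$$
It suffices to show that $\delta\theta=0$ in $\Omega^d_{R,L}$ modulo $\delta x_2,\dots,\delta x_d$. Apply Lemma 4.2 to $q_0$.

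Type (α) occurs only in case (i). There $\delta$ kills the nonzero image of $V_{q_0}$ in $L^*$. Since $\dim L=d$, we get $\delta\theta=0$.

In type (β), put $\nu=\partial q_0(\xi)|_L$. Then $\nu\wedge\theta=0$. In (i) this holds for degree reasons. In (ii) it holds because $\nu\wedge\theta=2q_0(\xi)\,z_0\wedge\dots\wedge z_d$. As $\nu$ is unimodular, it divides $\theta$. Hence $\delta\theta=0$.

### 6.2. The case $r=2d$: a nondegenerate pencil

Call $q\in\mathcal Q$ *exceptional* if it is degenerate and $\partial\bar q\ne0$. By Lemma 5.3, an exceptional $q$ has $t\ne0$, $V_q=\langle t,y\rangle$ for some $y$, and $\bar q$ of rank one. In particular $p\ne2$.

The images in $\mathcal P$ of two exceptional quadrics are proportional. Otherwise their sum would have rank at most three and reduction of rank two, against Lemma 5.3.

If $\dim\mathcal P=2$, there is no exceptional quadric. Indeed, in that case $d=2$, and an exceptional quadric would give $\dim\bar V=3$ and $\mathcal Q'=\langle y^2,q'\rangle$. Let $0\neq v\in\bar V^*$ satisfy $y(v)=0$. Then $\dim v^\perp\ge2$. Apply Lemma 5.2 with $W$ a two-dimensional lift of $\ker v\subset\bar V$. It gives $\dim v^\perp=2$ and $v\in v^\perp$. As this holds for all such $v$, we have $q'=yl$ for a linear form $l$. But a common zero $v$ of $y$ and $l$ has $v^\perp=\bar V^*$, a contradiction.

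So in all cases some plane in $\mathcal P$ contains the image of no exceptional quadric. Lifting it, we find $q_1,q_2\in\mathcal Q$ whose nontrivial linear combinations are all nondegenerate. By Lemma 6.1, $p>0$ and $p\mid d$.

### 6.3. The case $r=2d$, $d\ge3$

Absorbing higher order terms into the coefficients, lift $q_1$ to a quadratic form over $A$ that vanishes on a minimal system of generators of $\mathfrak m$. A nondegenerate form of even rank over a strictly henselian ring is split. So $\mathfrak m$ has generators $y_1,\dots,y_{2d}$ on which
$$f=y_1y_2+\dots+y_{2d-1}y_{2d}$$
vanishes. Put $D=\Lambda[y]/(f)$. It maps to $A$.

The space $\bar V^*$ contains a nondegenerate subspace of dimension $2d-2\ge d+1$. So we can choose $L\subset\bar V^*$ of dimension $d+1$ on which $f$ defines a smooth quadric. Lift $L$ to a direct summand of $\Lambda^{2d}$, with equations $x=(x_2,\dots,x_d)$. These equations are not general, and we will not use branches.

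Complete $x$ to a system of linear coordinates by $z_0,\dots,z_d$. Write $f|_L=\sum_{i\le j}a_{ij}z_iz_j$, and put
$$w_i=\partial f/\partial z_i,\qquad\omega_i=(-1)^i\,dw_0\cdots\widehat{dw_i}\cdots dw_d,\qquad\beta=\sum_{i\le j}a_{ij}z_i\,\omega_j .$$

Let $b$ be the polar matrix of $f|_L$. On $L$ we have $dz_i\wedge\omega_j=\operatorname{adj}(b)_{ij}\,dz_0\cdots dz_d$. Hence
$$d\beta|_L=\tfrac{d+1}2\det(b)\,dz_0\cdots dz_d,$$
where the coefficient is read as an integer polynomial in the $a_{ij}$. This coefficient is a unit. Indeed $p\nmid d+1$, and for $p=2$ the element $\det(b)/2$ is the half-discriminant of a smooth quadric in an odd number of variables.

Since $L\subset\bar V^*$, the ring $B=A/(x,\mathfrak m^2)$ is a test ring. By (T2) and Corollary 2.3, $\beta\ne0$ in $\pi_d(H^c(A)/\!/x)$.

We now show that this class is zero. Let $Y_D$ be the blow-up of the vertex of $\operatorname{Spec}D$. It is smooth over $\Lambda$. Let $\mathcal M_D$ be its Hochschild homology sheaf relative to the exceptional divisor. Then
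$$\pi_j\mathcal M_D=\big(\textstyle\bigwedge^j\mathcal E\big)(1-j),\qquad\mathcal E=\operatorname{coker}\big(df\colon\mathcal O(-1)\to\mathcal O^{2d}\big).$$
The sections $x_i$ of $\mathcal O(1)$ form a regular sequence. Their zero scheme $C$ is the total space of $\mathcal O(-1)$ over the quadric $X=\{f=0\}\subset\mathbb P(L)$.

By Step 1 of Proposition 4.1, $\beta$ lifts to $\mathcal M_D(d)$. As in (4.2), its class in $H^c(A)/\!/x$ is the image of its restriction
$$\beta_C\in\pi_dR\Gamma(C,\mathcal M_D(d)|_C).$$

The formula for $\mathcal E$ also defines a bundle on $\mathbb P(L)$. Its exterior powers have Koszul resolutions whose $a$-th terms are sums of copies of $\mathcal O(-a)$. So they are $0$-regular, and their restrictions to $X$ are $1$-regular. For $i\ge1$ this gives
$$H^i\big(C,(\textstyle\bigwedge^{d+i}\mathcal E)(1-i)\big)=\bigoplus_{l\ge1}H^i\big(X,(\bigwedge^{d+i}\mathcal E)(l-i)\big)=0 .$$
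By the hypercohomology spectral sequence, $\beta_C$ is determined by the section $\beta$ of $(\bigwedge^d\mathcal E)(1)$ on $C$.

Modulo $x$ we have $df=\sum z_i\,dw_i$. Wedging with products of $d-1$ of the $dw_l$ gives $z_i\omega_j=z_j\omega_i$ on $C$. Therefore $z_l\beta=f|_L\cdot\omega_l=0$ for all $l$. The $z_l$ generate $\mathcal O(1)$ on $C$, so $\beta_C=0$. This is the desired contradiction.

### 6.4. The case $d=2$, $r=4$

Here $p=2$. Take $W=V$, so that $Z=\operatorname{Proj}\operatorname{gr}_{\mathfrak m}A\subset\mathbb P^3$.

The Pfaffian of $q_2+Tq_1$ is an irreducible quadratic. Its root $a$ generates a quadratic extension $k'$, with $a^2\in k$. Regard alternating polar forms as bivectors, and write
$$\partial(q_2+aq_1)=u_1\wedge u_2,\qquad u_i=h_i+ag_i,\quad g_i,h_i\in V.$$
Then $\alpha=\partial q_1=g_1\wedge h_2+g_2\wedge h_1$ has rank four. So $g_1,h_1,g_2,h_2$ is a basis of $V$, and $\bar\alpha\ne0$. Let $\Gamma\subset\mathbb P^3_k$ be the image of the $k'$-line $u_1=u_2=0$. It is an integral curve of degree two.

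*Suppose $\Gamma\not\subset Z$.* We may assume that the branches avoid $\Gamma$. Over $\bar R\otimes_kk'$, the element $\xi(u_1)u_2+\xi(u_2)u_1$ is then unimodular, and $\delta$ kills it by (4.3). So $\delta u_1\wedge\delta u_2=0$. Taking the coefficient of $a$ gives $\delta\alpha=0$. This contradicts Lemma 5.1(1).

*Hence $\Gamma\subset Z$.* Then $q_2+aq_1$ vanishes on the radical of its polar form, so it is a nondegenerate binary form in $u_1,u_2$. After changing the $u_i$, it equals $u_1u_2$. Thus
$$q_1=g_1h_2+g_2h_1,\qquad q_2=h_1h_2+a^2g_1g_2 .$$
These quadrics meet in a curve of degree four. It contains $\Gamma$ and the two lines $\Gamma_i=\{g_i=h_i=0\}$. So it is their union, and the complete intersection ring $\operatorname{Sym}V/(q_1,q_2)$ is reduced.

If $Z$ contained both lines, this ring would equal $\operatorname{gr}_{\mathfrak m}A$. Then $A$ would be a complete intersection, against Proposition 3.3. So we may assume that every branch lies over $\Gamma$ or $\Gamma_1$.

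Make $V$ a $k'$-vector space by declaring $h_i=a\cdot g_i$. Put $w=a\cdot x_2$, and let $y\in\{g_1,h_1\}$. Over $\Gamma_1$ we have $\delta y=0$ by (4.3). Over $\Gamma$ the normal ring $\bar R$ contains $k'$, and $\xi(w)=a\,\xi(x_2)$. So $\xi(w)\,\delta y=0$ in $\Omega^1_{R,L}$ at every branch.

Let $B=A/(p,x_2,\mathfrak m^2)$. Formula (4.1) now gives
$$w\,dy=x_1\sum_R\rho_R(\eta_R)\quad\text{in }\Omega^1_B,\qquad\text{for some }\eta_R\in\Omega^1_R(\log).$$
For $z\in V$ we have $dz\cdot\rho_R(\eta_R)=x_1\rho_R(\delta z\wedge\eta_R)$, and this vanishes in $\mathrm{HH}_2(B/k,k)$. Since $\dim V_B\ge2$, (T1) shows that $\rho_R(\eta_R)\in\mathfrak m\Omega^1_B$. Hence $w\,dy=0$. By (T2),
$$w\wedge g_1=w\wedge h_1=0\quad\text{in }\textstyle\bigwedge^2V_B.$$

For general $x_2$, the plane $k'x_2=\langle x_2,w\rangle$ meets both $k'g_1$ and $kt$ trivially. So $w\ne0$ in $V_B$, and $w,g_1,h_1$ span $V_B$. This contradicts $\dim V_B\ge2$.

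All cases are excluded. **This proves Theorem A.** ∎

## 7. Proof of Theorem B

By Theorem A it suffices to consider a local ring of dimension $d$ with regular punctured spectrum. It is normal, because a $K_2$-regular noetherian $\mathbb Q$-algebra with finite normalization is normal [HW, Theorem 0.1]. Pass to the Setting of §2 with $n=d$, and take $\Lambda=k$. By excellence, $A$ is normal with regular punctured spectrum.

The characteristic zero part of the proof of Proposition 2.2 shows that $H\simeq H^c$ on regular rings. So $F=R\Gamma_{\mathfrak m}F$. This complex is $d$-connective, and its homotopy groups are torsion modules.

Let $J$ be the module of continuous $d$-forms of $A/k$ modulo torsion. It has rank one, and $J^{**}=\omega_A$. Consider the Hochschild–Kostant–Rosenberg projection $H(A)\to J[d]$. Its restriction to $F$ is null, because $\operatorname{Hom}(\pi_dF,J)=0$. So it extends to $H^c(A)$.

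Hence, for $W=V$ and $i=0$, formula (4.1) holds in $J/(x_2,\dots,x_d)J$. The proof of Lemma 5.1 now gives two facts:

- $\mathfrak mJ=(x_1,\dots,x_d)J$;
- the surjection $\bigwedge^dV\to J/\mathfrak mJ$ factors through $\bigoplus_R\Omega^d_{R,L}$.

Each $\bar R$ is essentially smooth of dimension $d-1$ over $k$, so $\Omega^d_{R,L}$ is a cyclic $R_L$-module. The exceptional divisor of the normalized blow-up has degree equal to the multiplicity $e(A)$. Therefore
$$\operatorname{length}J/(x_1,\dots,x_d)J\le\sum_R\operatorname{length}R_L\le e(A)=e(x_1,\dots,x_d;J).$$

This forces $J$ to be a maximal Cohen–Macaulay module [BH, §4.7]. In particular $J$ is reflexive, so $J=\omega_A$. By duality, $A=\operatorname{Hom}(\omega_A,\omega_A)$ is Cohen–Macaulay. Then $\omega_A/(x_1,\dots,x_d)\omega_A$ is a faithful module over $A/(x_1,\dots,x_d)$, and it is killed by $\mathfrak m$. So $\mathfrak m=(x_1,\dots,x_d)$, and $A$ is regular. ∎

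## References

- [AN] B. Antieau, T. Nikolaus, *Cartier modules and cyclotomic spectra*, J. Amer. Math. Soc. 34 (2021).
- [BH] W. Bruns, J. Herzog, *Cohen–Macaulay rings*, revised ed., Cambridge, 1998.
- [CHW] G. Cortiñas, C. Haesemeyer, C. Weibel, *K-regularity, cdh-fibrant Hochschild homology, and a conjecture of Vorst*, J. Amer. Math. Soc. 21 (2008).
- [CHWW] G. Cortiñas, C. Haesemeyer, M. Walker, C. Weibel, *Bass' NK groups and cdh-fibrant Hochschild homology*, Invent. Math. 181 (2010).
- [CMM] D. Clausen, A. Mathew, M. Morrow, *K-theory and topological cyclic homology of henselian pairs*, J. Amer. Math. Soc. 34 (2021).
- [GH] T. Geisser, L. Hesselholt, *On a conjecture of Vorst*, Math. Z. 270 (2012).
- [GK] O. Gabber, S. Kelly, *Points in algebraic geometry*, J. Pure Appl. Algebra 219 (2015).
- [HH] C. Haesemeyer, G. Henderson-Walshe, *$K_2$-regularity is equivalent to smoothness for toric varieties*, arXiv:2608.27761.
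- [HW] C. Haesemeyer, C. Weibel, *$K_2$-regularity and normality*, Ann. K-Theory 11 (2026); arXiv:2501.01567.
- [KST] M. Kerz, F. Strunk, G. Tamme, *Towards Vorst's conjecture in positive characteristic*, Compos. Math. 157 (2021); arXiv:1812.05342.
- [LT] M. Land, G. Tamme, *On the K-theory of pullbacks*, Ann. of Math. 190 (2019).
- [MMRS] L. Ma, P. McDonald, R. R.G., K. Schwede, *The Briançon–Skoda theorem for pseudo-rational and Du Bois singularities and uniformity in excellent rings*, arXiv:2510.11540.
- [NS] T. Nikolaus, P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).
- [Pa] S. G. Park, *Upper bound on the multiplicity of rational and Du Bois singularities*, arXiv:2509.21807.
- [Sh] W. Shen, *On higher Du Bois singularities and K-regularity*, arXiv:2504.12402.
- [SS] M. Satriano, W. Shen, *K-regularity for finite quotient singularities*, arXiv:2609.21043.
- [TT] R. Thomason, T. Trobaugh, *Higher algebraic K-theory of schemes and of derived categories*, Grothendieck Festschrift III, 1990.
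- [vdK1] W. van der Kallen, *Le $K_2$ des nombres duaux*, C. R. Acad. Sci. Paris 273 (1971).
- [vdK2] W. van der Kallen, *Descent for the K-theory of polynomial rings*, Math. Z. 191 (1986).
- [Vo] T. Vorst, *Localization of the K-theory of polynomial extensions*, Math. Ann. 244 (1979).
- [Voe] V. Voevodsky, *Unstable motivic homotopy categories in Nisnevich and cdh-topologies*, J. Pure Appl. Algebra 214 (2010).
- [We1] C. Weibel, *Mayer–Vietoris sequences and module structures on $NK_*$*, Lecture Notes in Math. 854, 1981.
- [We2] C. Weibel, *The K-book*, Amer. Math. Soc., 2013.
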